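\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Ospin}{\Omega^{\rm spin}}
\newcommand{\OSO}{\Omega^{\rm SO}}
\newcommand{\inte}{\operatorname{int}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Toral Classes and Positive Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $n\ge 2p-1$. We show that the $n$-torus is spin
bordant, over the classifying space of $(\Z/p)^n$, to a manifold of positive
scalar curvature. It follows that Rosenberg's conjecture on positive scalar
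curvature holds in these dimensions for elementary abelian $p$-groups of
arbitrary rank. For elementary abelian $3$-groups this is the full conjecture.

The proof fills in a union of $p$ tori by an orbifold whose singularities have
codimension at least four.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

The surgery theorem of Gromov--Lawson \cite{GL} and Schoen--Yau \cite{SY} turns
the existence of a metric of positive scalar curvature into a problem in
bordism theory. For simply connected closed manifolds of dimension $\ge5$ this
problem is solved. Such a metric exists unless the manifold is spin and the
index $\alpha(M)\in KO_n(\mathrm{pt})$ of its Dirac operator is nonzero
\cite{GL,St}.

Finite fundamental groups come next. If the order is odd, then twisting the
Dirac operator with flat bundles gives no new obstruction, and the
Gromov--Lawson--Rosenberg conjecture takes the following form
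\cite[Conj.~1.2]{R}.

\medskip
{\bf Rosenberg's Conjecture.}
{\em A closed connected manifold of dimension $\ge5$ with fundamental group of
odd order has a metric of positive scalar curvature if its universal cover has
one.}
\medskip

Kwasik and Schultz \cite{KS} proved this for spin manifolds whose fundamental
group has periodic cohomology. B\"ar and Dahl \cite{BD} used their result to
determine the space of harmonic spinors of a generic metric, and pointed out
that the argument applies to every group of odd order for which the conjecture
is true. The question about harmonic spinors was later settled by Ammann, Dahl
and Humbert \cite{ADH} with the help of surgery in codimension two. That tool
is not available for scalar curvature.

The simplest non-periodic groups are the elementary abelian groups $(\Z/p)^r$.
For them Botvinnik and Rosenberg \cite{BR1,BR2}, with a correction by Hanke
\cite{H16}, proved the conjecture for all $n$-manifolds on which every product
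of $n$ classes in $H^1(M;\Z/p)$ vanishes. Hanke \cite{H21} extended the
non-spin case of this result to all abelian groups of odd order. The excluded
manifolds are called {\em $p$-toral}. The basic example arises from the torus
$T^n$ by surgeries on circles which reduce its fundamental group to
$(\Z/p)^n$.

\medskip
{\bf Toral Problem.}
{\em Let $p$ be an odd prime. Can a $p$-toral manifold carry a metric of
positive scalar curvature?}
\medskip

For $p=2$ real projective spaces are examples, and Joachim \cite{J} showed that
the oriented bordism class of $T^n\to B(\Z/2)^n$ has a representative of
positive scalar curvature for $n\ge3$. For odd $p$ no example was known in any
dimension. Hanke raised the possibility that there is none
\cite[Rem.~1.4]{H21}, and Gromov and Hanke single out the problem in
\cite{GH}. In support of a negative answer, there is no example in dimension
three, and Schick's counterexample \cite{Sch} to the Gromov--Lawson--Rosenberg
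conjecture is a $5$-torus with fundamental group reduced to $\Z^4\times\Z/3$.

We show that the answer is nevertheless positive for every odd prime.

\medskip
{\bf Theorem~\ref{thm-toral}.}
{\em Let $p$ be an odd prime and $n\ge2p-1$. Then $T^n\to B(\Z/p)^n$ is spin
bordant to a manifold of positive scalar curvature.}
\medskip

This allows us to drop the hypothesis on cup products from the theorem of
Botvinnik and Rosenberg, in a range of dimensions which does not depend on the
rank of the group.

\medskip
{\bf Theorem~\ref{thm-elementary}.}
{\em Let $p$ be an odd prime. Rosenberg's conjecture holds for the groups
$(\Z/p)^r$, $r\ge1$, in all dimensions $n\ge2p-1$. In particular, it holds
without restriction for elementary abelian $3$-groups.}
\medskip

We also obtain results for other abelian groups and for groups such as
$SL_2(\F_{3^k})$, see Theorems~\ref{thm-abelian} and \ref{thm-sylow}. For
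$p\ge5$ the dimensions $4\le n\le2p-2$ of the Toral Problem are not decided
here. For $p=3$ a separate construction takes care of the one missing
dimension.

\medskip
{\bf Theorem~\ref{thm-four}.}
{\em A $3$-toral $n$-manifold of positive scalar curvature exists if and only
if $n\ge4$.}
\medskip

The boundary of a regular neighborhood of a subcomplex of codimension $\ge3$
has positive scalar curvature. This observation is due to Gajer \cite{Ga} and
Carr \cite{Ca}, and equivariant handle arguments of the same kind appear in
\cite{H08}. We apply it to the singular set of an orbifold. The torus is the
boundary of an obvious orbifold over $B(\Z/p)^n$, namely the product of
$T^{n-1}$ and a disc with one cone point, but there the singular set has
codimension two. The new ingredient is an orbifold filling without strata of
codimension two. It exists for every modulus and leads to the following
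statement, in which $\tau_n(q)$ is the bordism class of $T^n\to B(\Z/q)^n$.

\medskip
{\bf Theorem~\ref{thm-filling}.}
{\em Let $q\ge2$ and $m\ge1$. The oriented bordism class
$\big(\sum_{t=0}^{q-1}t^m\big)\,\tau_{2m+1}(q)$ is represented by a manifold of
positive scalar curvature, which can be chosen spin if $q$ is odd.}
\medskip

For $q=p$ and $m=p-1$ the coefficient is $-1$ modulo $p$. This accounts for
the dimension $2p-1$.

\section{Bordism and toral classes}

All manifolds are smooth. For a group $\pi$ we write $\OSO_n(B\pi)$ and
$\Ospin_n(B\pi)$ for the bordism groups of closed oriented, respectively spin,
$n$-manifolds with a map to $B\pi$, or equivalently with a principal
$\pi$-bundle. We call a bordism class {\em positive} if it has a representative
with a metric of positive scalar curvature. The representative need not be
connected and the map to $B\pi$ is arbitrary. The positive classes form a
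subgroup. The product of a positive class with any class is positive, as one
sees by shrinking the first factor.

A connected manifold $M$ with fundamental group $\pi$ is always equipped with
the classifying map of its universal cover. The surgery theorem has the
following well-known consequence, see \cite{GL,R,RS}.

\begin{thm}\label{thm-bordism}
Let $M$ be a closed connected oriented manifold of dimension $n\ge5$ with
fundamental group $\pi$. Suppose that $M$ is spin and $[M]\in\Ospin_n(B\pi)$ is
positive, or that the universal cover of $M$ is not spin and
$[M]\in\OSO_n(B\pi)$ is positive. Then $M$ has a metric of positive scalar
curvature.
\end{thm}

We use two standard facts about odd order. A covering of odd degree induces an
injection in cohomology with coefficients in $\Z/2$, so its base is orientable,
or spin, if and only if its total space is. Moreover, if $\pi$ is finite of odd
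order, then the reduced bordism groups of $B\pi$ are finite of odd order. Since
spin and oriented bordism agree after inverting $2$, the forgetful map
\begin{equation}\label{eq-forget}
\widetilde\Omega^{\rm spin}_n(B\pi)\longrightarrow
\widetilde\Omega^{\rm SO}_n(B\pi)
\end{equation}
is then an isomorphism.

The following terminology is that of \cite{H21}.

\begin{definition}
Let $p$ be a prime. A closed oriented manifold $M$ of dimension $n\ge1$ is
{\em $p$-toral} if for some $\ell\ge1$ there are
$c_1,\dots,c_n\in H^1(M;\Z/p^\ell)$ with
$\langle c_1\cup\dots\cup c_n,[M]\rangle\ne0$. Otherwise it is
{\em $p$-atoral}.
\end{definition}

For $q\ge2$ the {\em toral class} $\tau_n(q)\in\OSO_n(B(\Z/q)^n)$ is represented
by the map $T^n=B\Z^n\to B(\Z/q)^n$ given by reduction modulo $q$. It is the
$n$-fold external product of the generator $\tau_1(q)$ of
$\OSO_1(B\Z/q)\cong\Z/q$. In particular $q\,\tau_n(q)=0$. Giving each circle its
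bounding spin structure we also regard $\tau_n(q)$ as a reduced spin bordism
class.

\begin{thm}\label{thm-filling}
Let $q\ge2$, $m\ge1$ and $n=2m+1$. There are a closed oriented $n$-manifold $X$
of positive scalar curvature and a map $f:X\to B(\Z/q)^n$ such that
$$
[X,f]=\Big(\sum_{t=0}^{q-1}t^m\Big)\,\tau_n(q)
\qquad\text{in }\OSO_n(B(\Z/q)^n).
$$
If $q$ is odd, then $X$ can be chosen spin.
\end{thm}

Before proving this we deduce the result on toral classes.

\begin{thm}\label{thm-toral}
Let $p$ be an odd prime and $n\ge2p-1$. Then $\tau_n(p)$ is positive in
$\Ospin_n(B(\Z/p)^n)$, and hence in $\OSO_n(B(\Z/p)^n)$.
\end{thm}

\begin{proof}
By taking products with circles it suffices to treat $n=2p-1$. Apply
Theorem~\ref{thm-filling} with $q=p$ and $m=p-1$. By Fermat's little theorem
$\sum_{t=0}^{p-1}t^{p-1}\equiv-1 \pmod p$. We obtain a spin manifold $X$ of
positive scalar curvature with $[X,f]=-\tau_n(p)$ in oriented bordism. In
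particular $X$ is an oriented boundary. The reduced spin bordism classes
$\tau_n(p)$ and $[X,{\rm const}]-[X,f]$ therefore have the same image under
\eqref{eq-forget}. So they are equal, and the second one is positive.
\end{proof}

Theorem~\ref{thm-filling} is proved in Section~\ref{sec-proof}. The
applications in Section~\ref{sec-appl} depend only on its statement and on the
equivariant surgery theorem quoted as Theorem~\ref{thm-eqsurgery}.

\section{Proof of the filling theorem}\label{sec-proof}

Write $T^n=T^m\times T^{m+1}$. For $t\in\Z/q$ consider the map
$T^n\to B(\Z/q)^n$ which on fundamental groups is multiplication by $t$ on the
first factor and the standard map on the second. Its class is $t^m\tau_n(q)$.
We want to fill in the disjoint union of these $q$ tori.

View the union as a family over $T^m$. Over a contractible open set it looks
like a constant family of $q$ identical copies of $T^{m+1}$. Now $q$ copies of
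the generating circle of $B\Z/q$ bound a surface $\Sigma$ (Section~2.2), so
locally the family can be filled in using any one of the $m+1$ circle factors.
We cover $T^m$ by $m+1$ contractible open sets and use a different circle over
each of them, as in the Lusternik--Schnirelmann estimate of cup length. Where
$j$ of the sets overlap, the local fillings are joined by a product of $j$
copies of $\Sigma$ (Section~2.3). This product has $q^j$ corners where only $q$
are wanted, so we divide by a group of order $q^{j-1}$. Every nontrivial
element of this group rotates at least two factors, and the singularities of
the quotient therefore have codimension at least four. The main point is that
the principal bundle can be made equivariant (Section~2.4). The manifold $X$
will be the boundary of a neighborhood of the singular set (Section~2.1).

\subsection{Neighborhoods of singular sets}

Let $K$ be a finite group, $H\subset K$ a subgroup and $W$ an orthogonal
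representation of $H$. An {\em equivariant surgery of codimension $\dim W$} on a
$K$-manifold replaces an equivariantly embedded copy of
$K\times_H(S^{j-1}\times D(W))$, of full dimension, by
$K\times_H(D^j\times S(W))$. Here $H$ acts trivially on $D^j$. The following
version of the surgery theorem is due to B\'erard-Bergery \cite{BB}, see also
\cite{H08}.

\begin{thm}\label{thm-eqsurgery}
The existence of an invariant metric of positive scalar curvature on a closed
$K$-manifold is preserved by equivariant surgery of codimension $\ge3$.
\end{thm}

\begin{lemma}\label{lem-nbhd}
Let a finite abelian group $K$ act on a compact manifold $Z$, freely on
$\partial Z$. Suppose that the fixed set of each nontrivial element has
codimension $\ge3$. Then there is a compact invariant submanifold
$N\subset\inte Z$ of codimension zero such that $K$ acts freely on
$Z\setminus\inte N$ and $\partial N/K$ has a metric of positive scalar
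curvature.
\end{lemma}

\begin{proof}
We start with $N=\emptyset$ and go through the nontrivial subgroups of $K$ by
decreasing order. When we reach $H$, we assume that $\inte N$ contains the fixed
sets of all earlier subgroups and that $\partial N$ has an invariant metric of
positive scalar curvature.

Fix an auxiliary invariant metric on $Z$. At a point of $\partial N\cap Z^H$ the
outward unit normal of $N$ is fixed by $H$ and hence tangent to $Z^H$. So $Z^H$
is transverse to $\partial N$, and $Y=Z^H\setminus\inte N$ is a compact
$K$-manifold with boundary $Z^H\cap\partial N$. Its components may have
different dimensions. All its points have stabilizer exactly $H$, so $Y/K$ is a
compact manifold.

Enlarge $N$ by a thin invariant tubular neighborhood of $Y$ and round the
corners. To describe the effect, choose a handle decomposition of $Y/K$ relative
to its boundary and lift it to $Y$. Over a lifted handle $D^j\times D^{d-j}$ the
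normal bundle of $Y$ is $H$-equivariantly trivial, with fiber a representation
$\nu$ of dimension $\ge3$. Hence the enlargement consists in attaching finitely
many equivariant handles
$$
K\times_H\big(D^j\times D(W)\big),\qquad W=\R^{d-j}\oplus\nu,\qquad\dim W\ge3 .
$$
For $j=0$ this adds spheres of dimension $\ge2$ to the boundary, and we give them
the round metric. For $j>0$ it changes the boundary by an equivariant surgery of
codimension $\ge3$. By Theorem~\ref{thm-eqsurgery} the new boundary again has an
invariant metric of positive scalar curvature, and the new interior contains
$Z^H$.

After the last step $K$ acts freely outside $\inte N$, so the metric descends to
$\partial N/K$.
\end{proof}

\subsection{A surface with $q$ ends}

Let $\zeta=e^{2\pi i/q}$. On the smooth affine curve
$$
F=\{(\xi,\eta)\in\C^2\mid \xi^q-\eta^q=2\}
$$
we have the function $w=\xi^q-1=\eta^q+1$ and two commuting automorphisms of
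order $q$,
$$
g(\xi,\eta)=(\zeta\xi,\eta),\qquad h(\xi,\eta)=(\zeta\xi,\zeta\eta).
$$
The group generated by $h$ acts freely. We put $\Sigma=F/\langle h\rangle$. Then
$F\to\Sigma$ is a $g$-equivariant principal $\Z/q$-bundle, and $w:\Sigma\to\C$
is a proper map which identifies $\Sigma/\langle g\rangle$ with $\C$. We record
three properties.
\begin{itemize}
\item[(a)] Each nontrivial power of $g$ fixes exactly two points of $\Sigma$,
given by $\xi=0$ and $\eta=0$. They lie over $w=\mp1$, and we call them the
{\em branch points}.
\item[(b)] The subset $\{|w|>1\}$ of $\Sigma$ is a disjoint union of sheets
$\Sigma_t$, $t\in\Z/q$, with $g\Sigma_t=\Sigma_{t+1}$. Each sheet is mapped
diffeomorphically onto $\{|w|>1\}\subset\C$.
\item[(c)] On each sheet the holonomy of $F$ along a positively oriented circle
$|w|=R>1$ is the generator $h$.
\end{itemize}
Property (a) is immediate. For (b) note that $(\xi/\eta)^q=(w+1)/(w-1)$ has a
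holomorphic $q$-th root on $\{|w|>1\}$; the sheet $\Sigma_t$ is the one on which
$\xi/\eta\to\zeta^t$ as $w\to\infty$. For (c) note that $w+1$ and $w-1$ both wind
once around zero along the circle.

\subsection{The manifold $Z$}

Put $T=T^m$. Choose distinct points $\theta_0,\dots,\theta_m\in S^1$ and let
$$
U_i=(S^1\setminus\{\theta_i\})^m\subset T,\qquad i=0,\dots,m .
$$
These sets are contractible. They cover $T$, because the $m$ coordinates of a
point cannot take $m+1$ different values. Choose smooth functions
$\varphi_i:T\to[0,3]$ with $\varphi_i=3$ outside $U_i$ such that at each point
at least one of them vanishes. Define
$$
\Phi:T\times\Sigma^{m+1}\times\R\to\R^{m+1},\qquad
\Phi_i(b,z_0,\dots,z_m,r)=|w(z_i)|^2-\varphi_i(b)-r .
$$
For $I\subset\{0,\dots,m\}$ let $D_I$ be the submanifold of the domain on which
$z_i$ is a branch point for all $i\in I$. It has codimension $2|I|$. By Sard's
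theorem there is $\delta\in(0,1)^{m+1}$ which is a regular value of $\Phi|_{D_I}$
for every $I$, including $I=\emptyset$. We set
$$
Z=\Phi^{-1}(\delta)\cap\{r\le2\}.
$$
The group $(\Z/q)^{m+1}$ acts on $Z$ by $z_i\mapsto g^{k_i}z_i$. We are interested
in the subgroup
$$
K=\{(k_0,\dots,k_m)\in(\Z/q)^{m+1}\mid k_0+\dots+k_m=0\}.
$$

\begin{lemma}\label{lem-Z}
The space $Z$ is a compact stably parallelizable manifold of dimension $2m+2$
with the following properties.
\begin{enumerate}
\item At each point of $Z$ and for each $i$ we have $b\in U_i$ or $|w(z_i)|>1$.
\item The fixed set of each nontrivial element of $K$ has codimension $\ge4$.
\item The boundary has one component for each
$(t_0,\dots,t_m)\in(\Z/q)^{m+1}$, on which $z_i\in\Sigma_{t_i}$. For a suitable
invariant orientation of $Z$, the map
$$
(b,z_0,\dots,z_m,2)\mapsto(b,\arg w(z_0),\dots,\arg w(z_m))
$$
is an orientation preserving diffeomorphism from each component onto
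$T\times T^{m+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $Z$ we have
\begin{equation}\label{eq-Z}
|w(z_i)|^2=r+\varphi_i(b)+\delta_i,\qquad i=0,\dots,m .
\end{equation}
Taking an index with $\varphi_i(b)=0$ shows that $r>-1$. Since $w$ is proper, $Z$
is compact. If $b\notin U_i$, then \eqref{eq-Z} gives $|w(z_i)|^2>2$. This proves
(1).

For $r>1$, equation \eqref{eq-Z} says that $z_i$ lies on a circle of prescribed
radius $>1$ in one of the sheets. By (b), this part of $\Phi^{-1}(\delta)$
consists of $q^{m+1}$ copies of $T\times T^{m+1}\times(1,\infty)$. Hence $Z$ is a
manifold with boundary $\{r=2\}$. Its dimension is
$m+2(m+1)+1-(m+1)=2m+2$. It has trivial normal bundle in
$T\times\Sigma^{m+1}\times\R$, so it is stably parallelizable.

The group $(\Z/q)^{m+1}$ preserves $\Phi$ and the orientation of the ambient
manifold, and so it preserves the induced orientation of $Z$. It permutes the
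boundary components transitively and leaves the map in (3) invariant. The degree
of that map is therefore the same on all components. After reversing the
orientation of $Z$ if necessary we obtain (3).

By (a), the fixed set of $k\in K$ is $Z\cap D_I$ with $I=\{i\mid k_i\ne0\}$. By
the choice of $\delta$ it is empty or has codimension $2|I|$ in $Z$. If $k\ne0$,
then $|I|\ge2$ since the entries of $k$ add up to zero. This proves (2).
\end{proof}

\subsection{An equivariant principal bundle}

Let $A=(\Z/q)^m$ and let $E\to T$ be the standard principal $A$-bundle. We write
the action of $A$ additively, so that two points in the same fiber have a
difference in $A$.

For $t\in\Z/q$ let $tE$ be the quotient of $E\times A$ by the relations
$(e+a',a)\sim(e,a+ta')$. This makes sense because $qA=0$. We denote the class of
$(e,a)$ by $te+a$. Then $tE$ is a principal $A$-bundle over $T$ whose holonomy is
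$t$ times that of $E$. The {\em sum} of principal $A$-bundles $E_0,\dots,E_m$ over
a common base is their fiber product divided by the group
$\{(a_0,\dots,a_m)\mid\sum a_i=0\}$. It is a principal $A$-bundle, and its
holonomy is the sum of the holonomies.

\begin{lemma}\label{lem-bundle}
There is a $K$-equivariant principal $A$-bundle $\cE\to Z$ whose restriction to
the boundary component $(t_0,\dots,t_m)$ is isomorphic to the pullback of
$(t_0+\dots+t_m)E$ from $T$.
\end{lemma}

\begin{proof}
Fix $i$ and choose a section $\sigma_i$ of $E$ over $U_i$. Consider the open set
$$
Y_i=(U_i\times\Sigma)\ \cup\ \bigcup_{t\in\Z/q}(T\times\Sigma_t)\ \subset\
T\times\Sigma .
$$
Over $U_i\times\Sigma$ take the trivial $A$-bundle, and over $T\times\Sigma_t$ take
the pullback of $tE$. Glue them over $U_i\times\Sigma_t$ by identifying $a\in A$
with $t\sigma_i(b)+a$. The sheets are disjoint, so there is no cocycle condition
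to check. We obtain a principal $A$-bundle $\cE_i\to Y_i$.

For $b\in T$ and $e\in E_b$ we define $A$-equivariant maps
$$
g_e:(\cE_i)_{(b,z)}\longrightarrow(\cE_i)_{(b,gz)},\qquad (b,z)\in Y_i,
$$
by the formulas
$$
g_e(a)=a+(e-\sigma_i(b))\quad\text{if }b\in U_i,\qquad\quad
g_e(te+a)=(t+1)e+a\quad\text{if }z\in\Sigma_t .
$$
They agree where both apply. Indeed, put $d=e-\sigma_i(b)$. The element $a$ is
glued to $t\sigma_i(b)+a=te+(a-td)$. The second formula sends this to
$$
(t+1)e+(a-td)=(t+1)\sigma_i(b)+(a+d),
$$
which is glued to $a+d$, as required. From either formula one reads off that
\begin{equation}\label{eq-ge}
g_e^{\,q}={\rm id},\qquad g_{e+a}(x)=g_e(x)+a\quad\text{for }a\in A .
\end{equation}

By Lemma~\ref{lem-Z}(1), the projection $(b,z_0,\dots,z_m,r)\mapsto(b,z_i)$ maps
$Z$ into $Y_i$. Let $\cE$ be the sum of the pullbacks of $\cE_0,\dots,\cE_m$ to
$Z$. On the boundary component $(t_0,\dots,t_m)$ the $i$-th summand is the
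pullback of $t_iE$, so $\cE$ has the asserted restriction.

For $k\in K$ and a point $[x_0,\dots,x_m]$ of $\cE$ lying over $b\in T$, choose
$e\in E_b$ and put
$$
k\cdot[x_0,\dots,x_m]=[g_e^{k_0}x_0,\dots,g_e^{k_m}x_m].
$$
By \eqref{eq-ge}, replacing $e$ by $e+a$ changes the right hand side by
$(k_0+\dots+k_m)a=0$. So it does not depend on $e$. Using local sections of $E$
we see that it is smooth. For fixed $e$ the formula is a group action, again by
\eqref{eq-ge}. It commutes with $A$ and covers the action of $K$ on $Z$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-filling}}

Write $(\Z/q)^n=A\times(\Z/q)^{m+1}$. Let $\cP\to Z$ be the fiber product of $\cE$
with the pullback of $F^{m+1}\to\Sigma^{m+1}$. We let $k\in K$ act on the $i$-th
copy of $F$ by $g^{k_i}$. Then $\cP$ is a $K$-equivariant principal
$(\Z/q)^n$-bundle.

The group $K$ permutes the components of $\partial Z$ freely. By
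Lemma~\ref{lem-Z}(2) we can therefore apply Lemma~\ref{lem-nbhd}. With $N$ as in
that lemma,
$$
Z'=(Z\setminus\inte N)/K
$$
is a compact oriented manifold, and $\cP$ descends to a principal
$(\Z/q)^n$-bundle over it. Thus $Z'$ is an oriented bordism over $B(\Z/q)^n$
between $\partial Z/K$ and the manifold $X=\partial N/K$, which has positive
scalar curvature. If $q$ is odd, then $Z'$ has a stably parallelizable covering
of odd degree. In this case $Z'$ and $X$ are spin.

It remains to compute the class of $\partial Z/K$. The $K$-orbits of boundary
components are indexed by $t=t_0+\dots+t_m\in\Z/q$. By Lemma~\ref{lem-Z}(3) each
orbit contributes one copy of $T^m\times T^{m+1}$ with its standard orientation.
By Lemma~\ref{lem-bundle} and property (c), its map to $B(\Z/q)^n$ is homotopic to
a product of $n$ maps $S^1\to B\Z/q$. The first $m$ of these represent
$t\,\tau_1(q)$ and the last $m+1$ represent $\tau_1(q)$. The product represents
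$t^m\tau_n(q)$. Summing over $t$ proves Theorem~\ref{thm-filling}. \qed

\section{Finite fundamental groups and positive scalar curvature}
\label{sec-appl}

\subsection{Abelian groups}

We combine Theorem~\ref{thm-toral} with the known results for atoral manifolds.
Part (1) of the following theorem is from \cite{BR1,BR2,H16}, and part (2) is
\cite[Thm.~1.1]{H21}.

\begin{thm}\label{thm-atoral}
Let $M$ be a closed connected manifold of dimension $\ge5$ whose fundamental
group $\pi$ is abelian of odd order. Suppose that $M$ is $p$-atoral for all primes
$p$ dividing $|\pi|$. Then $M$ has a metric of positive scalar curvature in each
of the following cases.
\begin{enumerate}
\item The group $\pi$ is an elementary abelian $p$-group and the universal cover
of $M$ has such a metric.
\item The manifold $M$ is not spin.
\end{enumerate}
\end{thm}

Write $\pi=\bigoplus_i\Z/q_i$ with odd prime powers $q_i$. Below, $I$ runs through
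the $n$-element sets of indices for which all $q_i$, $i\in I$, are powers of the
same prime. Let $\tau_I$ be the bordism class of the corresponding coordinate
torus $T^n\to B\pi$, again with the bounding spin structure on each circle.

\begin{lemma}\label{lem-subtract}
Let $M$ be a closed connected oriented manifold of dimension $n\ge5$ with
fundamental group $\pi$. There are integers $k_I$ and a closed connected manifold
$M'$ with fundamental group $\pi$ such that $M'$ is $p$-atoral for all $p$
dividing $|\pi|$, $M'$ is spin if and only if $M$ is, and
$$
[M]=[M']+\sum_Ik_I\,\tau_I .
$$
This equation holds in $\Ospin_n(B\pi)$ if $M$ is spin and in $\OSO_n(B\pi)$
otherwise.
\end{lemma}

\begin{proof}
Let $x_i\in H^1(B\pi;\Z/q_i)$ be the coordinate classes. Put
$q_I=\min_{i\in I}q_i$ and let $x_I\in H^n(B\pi;\Z/q_I)$ be the product of the
reductions of the $x_i$, $i\in I$. Then $x_I$ takes the value $1$ on $\tau_I$ and
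vanishes on $\tau_J$ for $J\ne I$. Choose $k_I\equiv\langle x_I,[M]\rangle$
modulo $q_I$.

Form the connected sum of $M$ with tori representing $-\sum k_I\tau_I$, and kill
the kernel of the map from its fundamental group to $\pi$ by surgeries on
circles. Call the result $M'$. If $M$ is spin, we choose framings compatible with
the spin structure. If not, then the universal cover of $M$ is not spin either,
so $M$ contains an embedded $2$-sphere with nontrivial normal bundle. We perform
all modifications away from this sphere, and $M'$ is not spin.

By construction all $x_I$ vanish on $[M']$. The group $H^1(B\pi;\Z/p^\ell)$ is
generated by classes $c_i$, one for each $q_i$ which is a power of $p$. Here
$c_i$ is the reduction of $x_i$ if $q_i\ge p^\ell$, and the image of $x_i$ under
the inclusion $\Z/q_i\to\Z/p^\ell$ otherwise. Since $p$ is odd, $c_i^2=0$. The
product $\prod_{i\in I}c_i$ is the reduction of $x_I$ if $q_I\ge p^\ell$.
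Otherwise it is the image of an integer multiple of $x_I$ under the inclusion
$\Z/q_I\to\Z/p^\ell$. In both cases it vanishes on $[M']$, so $M'$ is $p$-atoral.
\end{proof}

\begin{thm}\label{thm-elementary}
Let $p$ be an odd prime and let $M$ be a closed connected manifold of dimension
$n\ge2p-1$ with fundamental group $(\Z/p)^r$, $r\ge1$. Then $M$ has a metric of
positive scalar curvature if and only if its universal cover has one.
\end{thm}

\begin{proof}
Note that $n\ge5$. Suppose that the universal cover of $M$ has positive scalar
curvature, and let $M'$ be as in Lemma~\ref{lem-subtract}. All $\tau_I$ are
positive by Theorem~\ref{thm-toral}.

We claim that the universal cover of $M'$ has a metric of positive scalar
curvature. In the non-spin case this holds by \cite{GL}. In the spin case consider
the homomorphism $\Ospin_n(B\pi)\to KO_n(\mathrm{pt})$ given by the
$\alpha$-invariant of the total space of the $\pi$-bundle. This invariant is zero
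for manifolds of positive scalar curvature \cite{Hi}. So the homomorphism vanishes
on $[M]$ and on all $\tau_I$, and hence on $[M']$. The claim now follows from
\cite{St}.

By Theorem~\ref{thm-atoral}(1) the class $[M']$ is positive. Thus $[M]$ is
positive, and Theorem~\ref{thm-bordism} gives the metric on $M$. The converse is
clear.
\end{proof}

The property of the fundamental group which is used in \cite{BD} is the
following one.

\begin{cor}
For $p$ odd and $n\ge2p-1$, every class in
$\widetilde\Omega^{\rm spin}_n(B(\Z/p)^r)$ is positive.
\end{cor}

\begin{proof}
After surgeries the class is represented by a connected manifold with fundamental
group $(\Z/p)^r$. The class has odd order and $KO_n(\mathrm{pt})$ has no odd
torsion, so the universal cover has vanishing $\alpha$-invariant. Apply \cite{St}
and Theorem~\ref{thm-elementary}.
\end{proof}

For non-spin manifolds we can allow cyclic factors of higher order. Only the
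number of these factors enters the dimension bound.

\begin{thm}\label{thm-abelian}
Let $M$ be a closed connected non-spin manifold of dimension $n\ge5$ with
fundamental group $\pi=\bigoplus_i\Z/q_i$ of odd order. Let $s_p$ be the number of
$q_i$ divisible by $p^2$. If $n\ge s_p+2p-1$ for all primes $p$ dividing $|\pi|$,
then $M$ has a metric of positive scalar curvature.
\end{thm}

\begin{proof}
If $I$ belongs to the prime $p$, then $q_i=p$ for at least $2p-1$ indices
$i\in I$. So $\tau_I$ is the image of a product of $\tau_{2p-1}(p)$ with circles,
and it is positive by Theorem~\ref{thm-toral}. The assertion follows from
Lemma~\ref{lem-subtract}, Theorem~\ref{thm-atoral}(2) and
Theorem~\ref{thm-bordism}.
\end{proof}

\subsection{Non-abelian groups}

For a closed spin manifold with an arbitrary finite fundamental group $\pi$ the
Dirac operator has an index $\alpha_\pi(M)\in KO_n(\R\pi)$. It vanishes if $M$ has
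positive scalar curvature, and the Gromov--Lawson--Rosenberg conjecture asserts
the converse for $n\ge5$, see \cite{R,RS}.

\begin{thm}\label{thm-sylow}
Let $n\ge5$ and let $\pi$ be a finite group. Suppose that for each prime $p$ the
Sylow $p$-subgroup of $\pi$ is cyclic, or generalized quaternion, or elementary
abelian with $3\le p\le(n+1)/2$. Then a closed connected spin $n$-manifold $M$
with fundamental group $\pi$ has a metric of positive scalar curvature if and only
if $\alpha_\pi(M)=0$.
\end{thm}

\begin{proof}
If $\alpha_\pi(M)=0$, then by restriction the index vanishes for every connected
covering of $M$. In particular the universal cover has positive scalar curvature
\cite{St}. The covering belonging to a Sylow subgroup has positive scalar curvature
by \cite{BGS} in the first two cases and by Theorem~\ref{thm-elementary} in the
third. By the transfer theorem of Kwasik and Schultz \cite{KS}, a closed spin
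manifold of dimension $\ge5$ with finite fundamental group has positive scalar
curvature if all these coverings do.
\end{proof}

For odd $p$ the Sylow $p$-subgroup of $SL_2(\F_{p^k})$ is $(\Z/p)^k$, the Sylow
$2$-subgroup is generalized quaternion, and the others are cyclic. So the
Gromov--Lawson--Rosenberg conjecture holds for all these groups in dimensions
$n\ge2p-1$. For $SL_2(\F_{3^k})$ it holds in all dimensions $n\ge5$.

\subsection{Dimension four}

For $p=3$ there is an explicit toral example one dimension below the range of
Theorem~\ref{thm-toral}. It is assembled from eight copies of the following piece.

Let $P=\F_3^2$ act on $\CP^2$ by the cyclic permutation of the coordinates and by
${\rm diag}(1,\zeta,\zeta^2)$, where now $\zeta=e^{2\pi i/3}$. The action preserves
the Fubini--Study metric and has no global fixed point. Every nontrivial element
is given by a matrix with eigenvalues proportional to $1,\zeta,\zeta^2$. Hence each
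of the four lines $\ell\subset P$ has three fixed points, which form one $P$-orbit.
At these points either generator of $\ell$ acts on the tangent space with
eigenvalues $\zeta,\zeta^{-1}$.

Remove small open balls of equal radius about the twelve points and divide by $P$.
The result is a compact oriented manifold $O$ with fundamental group $P$. Its
boundary consists of four lens spaces $L_\ell$.

The involution $\iota[z_0:z_1:z_2]=[z_0:z_2:z_1]$ normalizes $P$ and acts on it by
$-1$. For each $\ell$ it fixes one of the three fixed points of $\ell$. The sphere
about such a point is a reduction of the $P$-bundle over $L_\ell$ to the group
$\ell$. The bundle with these four reductions is classified by a map
$f:O\to BP$ with $f(L_\ell)\subset B\ell$, where we use the bar construction for
classifying spaces. The group cocycle
$$
c(y,y')=y_1y_2'-y_2y_1',\qquad y,y'\in P,
$$
represents twice the product of the two coordinate classes in $H^2(BP;\F_3)$. It
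vanishes identically on every line. So it pulls back under $f$ to a relative class
$\bar c\in H^2(O,\partial O;\F_3)$.

\begin{lemma}\label{lem-square}
We have $\langle\bar c^{\,2},[O,\partial O]\rangle=1$.
\end{lemma}

\begin{proof}
The space $\CP^2/P$ is obtained from $O$ by coning off the boundary components, so
$H^2(O,\partial O;\Z)=H^2(\CP^2/P;\Z)$. This group has rank one. It is torsion
free because $H_1(\CP^2/P;\Z)=P/\sum\ell=0$. The stabilizers act with determinant
one, so the canonical bundle descends to $\CP^2/P$. Its Chern class $\kappa$
satisfies $\langle\kappa^2,[O,\partial O]\rangle=9/|P|=1$. Hence $\kappa$ generates
$H^2(O,\partial O;\Z)$.

By duality $H^3(O,\partial O;\Z)\cong H_1(O;\Z)=P$. The coefficient sequence becomes
$$
0\longrightarrow\F_3\,\kappa\longrightarrow H^2(O,\partial O;\F_3)
\longrightarrow P\longrightarrow0 ,
$$
and $\iota$ acts on the last term by $-1$. The class $\bar c$ is $\iota$-invariant,
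since $\iota$ preserves the four reductions and $c(-y,-y')=c(y,y')$. It is therefore
a multiple of $\kappa$. It is nonzero, because $f$ is an isomorphism on fundamental
groups and so $f^*:H^2(BP;\F_3)\to H^2(O;\F_3)$ is injective. Thus
$\bar c=\pm\kappa$.
\end{proof}

\begin{thm}\label{thm-four}
A $3$-toral $n$-manifold of positive scalar curvature exists if and only if
$n\ge4$.
\end{thm}

\begin{proof}
There is clearly none for $n\le2$. By the geometrization theorem, a closed
connected oriented $3$-manifold of positive scalar curvature is a connected sum of
copies of $S^1\times S^2$ and spherical space forms. For each summand
$H^1(\,\cdot\,;\Z/3^\ell)$ is cyclic, so all products of classes of degree one
vanish. By taking products with circles, it remains to find an example with $n=4$.

Let $V=P\otimes P\cong\F_3^4$, and let $u$ and $v$ run through the four vectors
$(1,0)$, $(0,1)$, $(1,1)$, $(1,-1)$. The planes $P_u=u\otimes P$ and
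$Q_v=P\otimes v$ are copies of $P$ in $V$. They meet in the line $\ell_{uv}$ spanned
by $u\otimes v$. For fixed $u$ these are the four lines of $P_u$, and for fixed $v$
they are the four lines of $Q_v$.

Take copies $O_u\to BP_u$ and $O'_v\to BQ_v$ of $f:O\to BP$, and reverse the
orientation of each $O'_v$. For every pair $(u,v)$ glue $O_u$ to $O'_v$ along their
boundary components belonging to $\ell_{uv}$. For this we use a unitary isomorphism
of the tangent representations of $\ell_{uv}$ at the two chosen fixed points. We
obtain a closed oriented $4$-manifold $M$ with a map to $BV$, which sends the pieces
to $BP_u$ and $BQ_v$ and the gluing loci to $B\ell_{uv}$.

The $V$-covering of $M$ arises from the disjoint union of the manifolds
$V\times_{P_u}\CP^2$ and $V\times_{Q_v}\overline{\CP}{}^2$ by equivariant connected
sums, that is, by equivariant surgeries of codimension four. By
Theorem~\ref{thm-eqsurgery}, $M$ has a metric of positive scalar curvature.

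For $i=1,2$ define linear maps $r_i:V\to P$ by $r_i(y\otimes y')=y_iy'$. The class
$\omega_i\in H^2(M;\F_3)$ of the cocycle $r_i^*c$ is a product of two classes of
degree one. Since $r_i(Q_v)$ is a line, the cocycle vanishes identically on $Q_v$.
On $P_u$ it equals $u_i^2c$. So $\omega_i$ lifts to
$$
H^2\Big(M,\bigcup_vO'_v;\F_3\Big)=\bigoplus_uH^2(O_u,\partial O_u;\F_3)
$$
with components $u_i^2\,\bar c$. Lemma~\ref{lem-square} gives
$$
\langle\omega_1\cup\omega_2,[M]\rangle=\sum_uu_1^2u_2^2=2\ne0 ,
$$
and $M$ is $3$-toral.
\end{proof}

\begin{remark}
The four classes of degree one in this example are linearly independent, so
$\pi_1(M)\to V$ is onto. Surgeries on circles have codimension three. We can
therefore arrange that the example has fundamental group $(\Z/3)^4$.
\end{remark}

\begin{remark}
For $q=2$ and $m=1$, Theorem~\ref{thm-filling} says that $\tau_3(2)$ is positive in
oriented bordism, which recovers the result of Joachim quoted in the introduction.
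For an odd prime power $q=p^a$ and $m=p-1$ the coefficient $\sum t^m$ is congruent
to $-p^{a-1}$ modulo $q$. So $p^{a-1}\tau_n(p^a)$ is positive for $n\ge2p-1$. If
$a\ge2$, the coefficient is divisible by $p$ for every $m$, and our construction
does not decide whether $\tau_n(p^a)$ itself is positive.
\end{remark}

\end{document}
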